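\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}[theorem]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oP}{o_{\Prob}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\win}{\mathcal{W}}
\newcommand{\Mt}{M_{\mathrm{tot}}}

\title{Localization and Poisson statistics for one-dimensional Liouville Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One-dimensional Liouville Brownian motion is generated by a Krein string whose mass is a Gaussian multiplicative chaos. We describe the high-energy spectrum of this string in the whole subcritical phase. We first prove a Weyl law with an exponent $s<1/2$. We then show that all but a vanishing proportion of the eigenfunctions are exponentially localized, with the exact rate $\pi\cot(\pi s)$, and that the eigenvalues and localization centers converge locally to a Poisson process. In particular, the one-dimensional analogues of the quantum chaos conjectures of Berestycki and Wong fail at every subcritical coupling. The proof reads the growth of solutions off the Weyl law, and controls close pairs of eigenvalues by restarting the Pr\"ufer phase at a stopping point.
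\end{abstract}

\section{Introduction}

A Gaussian multiplicative chaos on a domain $D$ is the random measure formally given by
\begin{equation}\label{eq.gmc}
\mu(\mathrm{d}x)=\exp\Bigl(\gamma h(x)-\frac{\gamma^2}{2}\E h(x)^2\Bigr)\dd x,
\end{equation}
where $h$ is a centered Gaussian field with logarithmic covariance and $\gamma>0$ is a coupling constant (see \cite{Kah,RV} for background). Brownian motion run with speed measure $\mu$ is called Liouville Brownian motion \cite{Ber15,GRV}. A basic problem in the spectral geometry of Liouville quantum gravity is to describe the eigenvalues and eigenfunctions of its generator at high energy.

In the plane, Berestycki and Wong \cite{BW} proved a Weyl law. They conjectured that the finer structure is that of a chaotic quantum system: the eigenfunctions should equidistribute, and the eigenvalue spacings should follow the Gaussian orthogonal ensemble (see also \cite[Section~4.5]{Ber25}). On the line, the process was studied by Jin \cite{Jin} through the spectral theory of linear diffusions. To our knowledge, neither the shape of the eigenfunctions nor the spacing law had been determined there for any $\gamma>0$. We determine both, for every subcritical $\gamma$, and the answer is the opposite of quantum chaos.

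\paragraph{The Liouville string.}

Fix $\gamma\in(0,\sqrt2)$. Let $h$ be the field on $[0,1]$ with covariance $\log(1/|x-y|)$, and let $\mu$ be the chaos \eqref{eq.gmc}. On an interval $I\subseteq[0,1]$, the \emph{Liouville string} is the eigenvalue problem
\begin{equation}\label{eq.string}
-f''=\lambda f\mu\qquad\text{with } f=0 \text{ on } \partial I.
\end{equation}
Up to a factor of $2$, this is the eigenvalue equation for Liouville Brownian motion killed on leaving $I$. We write $\lambda_1(I)<\lambda_2(I)<\cdots$ for the eigenvalues and $N_I(\lambda)$ for the number of them in $(0,\lambda]$. When $I=[0,1]$ we drop $I$ from the notation. In that case $f_k$ denotes the $k$th eigenfunction, normalized in $L^2(\mu)$, and its \emph{center} $x_k$ is the median of the probability measure $f_k^2\mu$.

The results involve two constants,
\begin{equation}\label{eq.s}
s\coloneqq\frac{4+\gamma^2-\sqrt{16+\gamma^4}}{2\gamma^2}\in\Bigl(0,\frac12\Bigr)
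\qquad\text{and}\qquad
\kappa\coloneqq\pi\cot(\pi s)>0.
\end{equation}
They also involve the chaos $M$ built from the same field $h$ with $s\gamma$ in place of $\gamma$. We write $\Mt\coloneqq M([0,1])$ and $M[x,y]$ for the mass of the interval between $x$ and $y$, and we equip $[0,1]$ with the random distance $d(x,y)\coloneqq M[x,y]/\Mt$.

\paragraph{Main results.}

We begin with the Weyl law, on which the other results rest.

\begin{theorem}\label{thm.weyl}
There is a constant $c=c(\gamma)\in(0,\infty)$ such that for every interval $I\subseteq[0,1]$,
\[
\lambda^{-s}N_I(\lambda)\longrightarrow cM(I)\qquad\text{in } L^2 \text{ as } \lambda\to\infty.
\]
\end{theorem}

Next, we identify the profile of a typical eigenfunction on the exponential scale. Given $\eps>0$, call an index $k$ \emph{$\eps$-localized} if
\[
|f_k(x)|\le e^{-\kappa k\,d(x,x_k)+\eps k}
\qquad\text{and}\qquad
\max_J|f_k|\ge e^{-\kappa k\,d(J,x_k)-\eps k}
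\]
for every $x\in[0,1]$ and every closed interval $J\subseteq[0,1]$ of length at least $\eps$.

\begin{theorem}\label{thm.loc}
For every $\eps>0$, the proportion of $\eps$-localized indices in $\{1,\dots,n\}$ converges to $1$ in probability as $n\to\infty$.
\end{theorem}

\begin{remark}
Since $M$ has full support, it follows that $\frac1n\sum_{k\le n}\bigl|\int g f_k^2\dd\mu-g(x_k)\bigr|\to0$ in probability for every continuous $g$. Typical eigenfunctions therefore concentrate at single points, and quantum ergodicity fails.
\end{remark}

To describe the local statistics, we unfold the spectrum by setting $e_k\coloneqq c\Mt\lambda_k^s$, so that $e_k/k\to1$ in probability. Let $\Pi$ be, conditionally on $h$, a Poisson process on $\R\times[0,1]$ with intensity $\mathrm{d}t\otimes M/\Mt$. Point processes are given the vague topology.

\begin{theorem}\label{thm.poisson}
Let $U$ be uniform on $[0,1]$ and independent of $h$. As $T\to\infty$, the conditional law given $h$ of
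\[
\sum_{k\ge1}\delta_{(e_k-TU,\,x_k)}
\]
converges weakly, in probability, to the conditional law of $\Pi$.
\end{theorem}

This is a statement about a single sample of the string. It gives both the spacing law and the limit at a fixed energy.

\begin{corollary}\label{cor.spacing}
For every $t>0$, $\frac1n\#\{k\le n: e_{k+1}-e_k>t\}\to e^{-t}$ in probability as $n\to\infty$.
\end{corollary}

\begin{corollary}\label{cor.fixed}
As $\lambda\to\infty$, $\sum_k\delta_{(c\Mt(\lambda_k^s-\lambda^s),\,x_k)}\to\Pi$ in law.
\end{corollary}

\paragraph{Related work on singular strings and Poisson statistics.}

Weyl laws with anomalous exponents go back to work on self-similar measures and fractals, where Dirichlet--Neumann bracketing leads to a renewal equation; see Kigami and Lapidus \cite{KL}, Solomyak and Verbitsky \cite{SV}, and Hambly \cite{Ham} for a random setting. Our proof of Theorem~\ref{thm.weyl} follows this method for the mean and adds a variance estimate. Theorem~\ref{thm.weyl} is the one-dimensional counterpart of the Weyl law in \cite{BW}, although here the limit is the mass of a second chaos.

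Poisson statistics for random Schr\"odinger operators were first proved by Molchanov \cite{Mol} and Minami \cite{Min}. Germinet and Klopp \cite{GK} obtained spacing laws by matching eigenvalues with those of smaller boxes. We keep their general plan of localization, a bound on close pairs, and superposition. Their theorems do not apply here, since $\mu$ is singular, is correlated at all scales, and is observed at energies tending to infinity.

Three other ideas have clear precedents. The link between the density of states and the growth of solutions is Thouless's formula \cite{Tho}, which we use in the form of Titchmarsh's asymptotics for entire functions with real zeros \cite{Tit}. Our averaging over local perturbations is a version of the arguments of Wegner \cite{Weg} and Combes and Hislop \cite{CH}. Bounding close pairs by restarting a relative Pr\"ufer phase after one turn is an idea that we know from the work of Killip and Stoiciu on CMV matrices \cite{KS}.

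\paragraph{Remarks on the planar problem.}

Our proofs do not settle the planar conjectures of \cite{BW}. They use Pr\"ufer phases and the expression of solutions as spectral determinants, neither of which is available in the plane. On the line, we treat the exactly scale-invariant field, and we prove convergence in probability rather than almost surely. Such convergence persists under any absolutely continuous change of the law of the field.

\paragraph{Organization of the paper.}

Section~\ref{sec.setup} collects the properties of the chaos and of the string that we need, and explains the mechanism behind the results. Theorem~\ref{thm.weyl} is proved in Section~\ref{sec.weyl}. In Section~\ref{sec.pairs} we bound the number of close pairs of eigenvalues. Section~\ref{sec.loc} proves Theorem~\ref{thm.loc} and decouples the string, and Section~\ref{sec.poisson} proves Theorem~\ref{thm.poisson} and its corollaries.

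\section{The Liouville string and the setup for the proofs}\label{sec.setup}

In this section, we construct the field from a white noise and isolate the Gaussian variables over which we will average. We then recall some deterministic facts about strings. Throughout, $C$ denotes a finite constant that may depend on $\gamma$, and $\oP(a)$ is a quantity whose ratio to $a$ tends to $0$ in probability.

\subsection{The chaos and its basic properties}

We use a one-sided form of the cone construction of Bacry and Muzy \cite{BM}. Let $W$ be a white noise on $\R\times(0,\infty)$ with respect to the area measure $t^{-2}\dd v\dd t$. For $r\in(0,1]$, set
\[
\mathcal{C}(x)\coloneqq\{(v,t): x-(t\wedge1)<v\le x\}
\qquad\text{and}\qquad
h_r(x)\coloneqq W\bigl(\mathcal{C}(x)\cap\{t>r\}\bigr).
\]
The process $h_r$ is continuous and has variance $V_r\coloneqq1+\log(1/r)$. Its covariance at distance $\ell$ is $V_r-\ell/r$ for $\ell\le r$ and $\log(1/\ell)$ for $r\le\ell\le1$.

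Let $\zeta(q)\coloneqq2q+\gamma^2q(1-q)/2$. The number $s$ in \eqref{eq.s} is the smaller root of $\zeta(s)=1$. We record that
\begin{equation}\label{eq.zeta}
\zeta'(s)>0,\qquad \zeta(1/2)>1,\qquad \zeta(1)=2,\qquad \zeta(2s)=2-\gamma^2s^2>3/2.
\end{equation}
With $g_r\coloneqq\gamma h_r-\gamma^2V_r/2$, the measures $\mu$ and $M$ are the almost sure weak limits as $r\to0$ of $e^{g_r}\dd x$ and of
\[
M_r\coloneqq e^{s\gamma h_r-s^2\gamma^2V_r/2}\dd x=(e/r)^{1-2s}e^{sg_r}\dd x.
\]

We use the following standard facts about subcritical chaos \cite{BM,Kah,RV}. Its law is determined by the covariance of the field. Almost surely it has no atoms and has full support. Moreover, $\E\mu([0,1])=1$ and $\E\mu([0,1])^q<\infty$ for every real $q<2/\gamma^2$. Since $\gamma^2s^2<1/2$, the martingale $M_r(I)$ converges to $M(I)$ in $L^2$, and
\begin{equation}\label{eq.M2}
\E M(I)^2=\iint_{I\times I}|x-y|^{-\gamma^2s^2}\dd x\dd y\le C|I|^{3/2}.
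\end{equation}

On an interval $I$ of length $r$, the covariance of $h$ is $\log(r/\ell)+\log(1/r)$. Hence $\mu|_I$, transported to $[0,1]$, has the law of $re^{\gamma\omega-\gamma^2\E\omega^2/2}\mu$, where $\omega\sim\mathcal{N}(0,\log(1/r))$ is independent of $\mu$. This has two consequences. First,
\begin{equation}\label{eq.scaling}
N_I(\lambda)\overset{\text{law}}{=}N(\lambda Y_r),
\qquad\text{where } Y_r\coloneqq r^2e^{\gamma\omega-\gamma^2\E\omega^2/2}
\text{ satisfies } \E Y_r^q=r^{\zeta(q)}.
\end{equation}
Second, the moments of order $-1$ and of order slightly above $1$, with the Borel--Cantelli lemma over dyadic intervals, give exponents $a_1,a_2>0$ and an almost surely finite $Z$ such that
\begin{equation}\label{eq.holder}
Z^{-1}|I|^{a_1}\le\mu(I)\le Z|I|^{a_2}\qquad\text{for all intervals } I\subseteq[0,1].
\end{equation}

We can also write $\mu=e^{g_r}\mu^r$, where $\mu^r$ is the chaos built from the noise in $\{t\le r\}$. The measure $\mu^r$ is stationary and independent of $h_r$, and its restrictions to intervals at distance at least $r$ are independent. Its field has covariance $\log(r/\ell)-1+\ell/r$ at distance $\ell\le r$.

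The next lemma lets us multiply the mass of a chosen interval by an independent random factor.

\begin{lemma}\label{lem.bump}
Let $p<q$, $\eta\in(0,1]$ and $\mathcal{R}\coloneqq(p-\eta,q]\times(\eta/2,\eta]$. Let $\G$ be generated by the component of $W$ orthogonal to $\one_{\mathcal{R}}$. There is a continuous $\varphi\colon\R\to[0,1]$, equal to $1$ on $[p,q]$ and to $0$ outside $(p-\eta,q+\eta)$, and a centered Gaussian variable $\xi$ independent of $\G$, such that
\[
e^{-\xi\varphi}\mu \text{ and } e^{-s\xi\varphi}M \text{ are $\G$-measurable},
\qquad\text{and}\qquad
\E\xi^2=\frac{(\gamma\log2)^2\eta}{q-p+\eta}.
\]
The same decomposition holds simultaneously for finitely many disjoint rectangles, with independent $\xi$'s. It also holds, with a nondegenerate $\xi$, for the function $\varphi\equiv1$ on $[0,1]$.
\end{lemma}

\begin{proof}
Set $\varphi(x)\coloneqq\operatorname{area}(\mathcal{C}(x)\cap\mathcal{R})/\log2$ and $\xi\coloneqq\gamma\log2\cdot W(\mathcal{R})/\operatorname{area}(\mathcal{R})$. The area of $\mathcal{R}$ is $(q-p+\eta)/\eta$, and the properties of $\varphi$ follow by integration. For $r\le\eta/2$, the field $\gamma h_r-\xi\varphi$ is orthogonal to $W(\mathcal{R})$. The measurability therefore holds for the approximating measures, and it passes to the limit. Disjoint rectangles give orthogonal directions. For the last claim, use $\mathcal{R}=(-1,1]\times(1,\infty)$, which meets $\mathcal{C}(x)$ in a set of area $1$ for every $x\in[0,1]$.
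\end{proof}

We call $\varphi$ the \emph{bump} for $[p,q]$ with margin $\eta$.

\subsection{Some properties of strings}

The following facts hold for any finite mass without atoms and with full support; see \cite{DM,KK}. We write $N_I(\lambda;\nu)$ when the mass is $\nu$ instead of $\mu$.

By the min-max principle, $N_I(\lambda;\nu)$ is nondecreasing in $I$ and in the measure $\lambda\nu$. Imposing one more Dirichlet condition lowers a counting function by at most one. Thus, if $I$ is cut into intervals $I_1,\dots,I_m$, then
\begin{equation}\label{eq.bracket}
0\le N_I(\lambda)-\sum_{j=1}^mN_{I_j}(\lambda)\le m-1.
\end{equation}
The $k$th eigenfunction has $k$ nodal intervals $J$, and Lyapunov's inequality gives $\lambda_k(I)|J|\mu(J)\ge4$ on each of them. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq.apriori}
N_I(\lambda)\le\sqrt{\lambda|I|\mu(I)}.
\end{equation}
Also, $\max|f_k|\le\sqrt{\lambda_k}$, because $\int|f_k'|^2\dd x=\lambda_k$.

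Let $y(\cdot,\lambda)$ solve $-y''=\lambda y\mu$ with $y(0)=0$ and $y'(0)=1$. Then
\begin{equation}\label{eq.product}
y(x,\lambda)=x\prod_{k\ge1}\Bigl(1-\frac{\lambda}{\lambda_k([0,x])}\Bigr).
\end{equation}
Finally, the \emph{Pr\"ufer phase} of a real solution $f$ is a continuous function $\theta$ such that $(f,f')$ is a positive multiple of $(\sin\theta,\cos\theta)$. It solves
\begin{equation}\label{eq.prufer}
\mathrm{d}\theta=\cos^2\theta\dd x+\lambda\sin^2\theta\dd\mu.
\end{equation}
To the right of the initial point, the phase is continuous and strictly increasing in $\lambda$ and in its initial value. With a Dirichlet condition at the right endpoint $b$, the eigenvalues are the $\lambda$ for which $\theta(b,\lambda)\in\pi\Z$.

\subsection{Intuition on the localization}

Suppose that the zeros of the product \eqref{eq.product} have counting function close to $A\lambda^s$. Then the logarithm of its modulus is close to $\pi\cot(\pi s)A\lambda^s$ for most $\lambda>0$. For a smooth mass we have $s=1/2$, and this leading term vanishes. Here $s<1/2$, so the Weyl law alone forces solutions to grow exponentially at most energies.

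The difficulty is that the eigenvalues could all be exceptional energies. To exclude this, we change the mass where an eigenfunction lives. This moves the eigenvalue, but it does not move the exceptional set of any interval elsewhere. Once the eigenfunctions are localized, the spectrum is nearly a union of spectra of short strings, which can be shifted independently. Their superposition is close to a Poisson process provided that none of them has many close pairs. The rest of the paper carries out this plan.

\section{Asymptotics of the counting function}\label{sec.weyl}

We prove Theorem~\ref{thm.weyl} by first finding the asymptotics of the mean and then showing that the fine scales of the field contribute little variance.

\subsection{The mean}

\begin{lemma}\label{lem.mean}
The function $\lambda^{-s}\E N(\lambda)$ is bounded on $(0,\infty)$ and converges to some $c\in(0,\infty)$ as $\lambda\to\infty$. In particular, $\E N_I(\lambda)\le C|I|\lambda^s$ for all $I$ and $\lambda$.
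\end{lemma}

\begin{proof}
Put $a(t)\coloneqq e^{-st}\E N(e^t)$ and $Y\coloneqq Y_{1/2}$. Since $\E Y^s=1/2$, the weight $2Y^s$ defines a probability measure $\widehat{\Prob}$. Under it, $X\coloneqq-\log Y$ is Gaussian with mean $\zeta'(s)\log2>0$. Cutting $[0,1]$ in half and using \eqref{eq.scaling}, \eqref{eq.bracket} and \eqref{eq.apriori}, we get
\[
a(t)=\widehat{\E}a(t-X)+z(t)
\qquad\text{with}\qquad
0\le z(t)\le\min\bigl(e^{-st},e^{(1/2-s)t}\bigr).
\]
Let $S_n$ be the random walk with step $X$. By \eqref{eq.apriori} and \eqref{eq.zeta},
\[
\widehat{\E}a(t-S_n)\le e^{(1/2-s)t}\bigl(2\E Y^{1/2}\bigr)^n\longrightarrow0.
\]
Hence $a(t)=\sum_{n\ge0}\widehat{\E}z(t-S_n)$.

The function $z$ is continuous almost everywhere and decays exponentially, so it is directly Riemann integrable. The renewal theorem on the line \cite[Section~XI.9]{Fel} gives $a(t)\to c\coloneqq\int z\dd t/\widehat{\E}X$ as $t\to\infty$. If $z$ vanished almost everywhere, then so would $a$, so $c>0$. Boundedness follows from this limit and \eqref{eq.apriori}. The last claim follows from \eqref{eq.scaling} and $\zeta(s)=1$.
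\end{proof}

We need the same asymptotics conditionally on the coarse field $h_r$.

\begin{lemma}\label{lem.fine}
Fix $r\in(0,1]$. There is a $C_r$ such that $\E N_I(\lambda;\mu^r)\le C_r|I|\lambda^s$ for all $I$ and $\lambda$. For every deterministic continuous function $g$,
\[
\lim_{\lambda\to\infty}\lambda^{-s}\E N_I(\lambda;e^g\mu^r)=c\,(e/r)^{1-2s}\int_Ie^{sg}\dd x.
\]
\end{lemma}

\begin{proof}
Choose $L$ so that the event $\{\min g_r\ge-L\}$ has probability at least $1/2$. It is independent of $\mu^r$, so $\E N_I(\lambda;\mu^r)\le2\E N_I(e^L\lambda)$. This proves the bound.

Let $J$ have length $\rho<r$. Add to the field of $\mu^r$ an independent continuous Gaussian process $b$ on $J$ with covariance $(\rho-\ell)/r$, that is, a translated copy of $\sqrt{\rho/r}\,h_1(\cdot/\rho)$. The sum has covariance $\log(\rho/\ell)+w$, where $w\coloneqq\log(r/\rho)-1+\rho/r\ge0$. Put $\tilde b\coloneqq\gamma b-\gamma^2\rho/(2r)$. As in \eqref{eq.scaling}, the variable $N_J(\lambda;e^{\tilde b}\mu^r)$ has the law of $N(\lambda\rho^2e^{\gamma\omega-\gamma^2w/2})$ with an independent $\omega\sim\mathcal{N}(0,w)$. Since $\gamma^2s(1-s)/2=1-2s$, Lemma~\ref{lem.mean} gives
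\[
\lambda^{-s}\E N_J(\lambda;e^{\tilde b}\mu^r)\longrightarrow c\rho^{2s}e^{-(1-2s)w}=\rho c_re^{-(1-2s)\rho/r},
\qquad\text{where } c_r\coloneqq c\,(e/r)^{1-2s}.
\]

Let $a_+(\rho)$ and $a_-(\rho)$ be the upper and lower limits of $\rho^{-1}\lambda^{-s}\E N_J(\lambda;\mu^r)$, and let $B\coloneqq\max_J|\tilde b|$. Monotonicity and independence give, for every $\delta>0$,
\[
\Prob[B\le\delta]\,e^{-s\delta}a_+(\rho)\le c_re^{-(1-2s)\rho/r}\le e^{s\delta}a_-(\rho)+C_r\E\bigl[e^{sB}\one_{B>\delta}\bigr].
\]
As $\rho\to0$, we have $\E[e^{sB}\one_{B>\delta}]\to0$, so $a_\pm(\rho)\to c_r$. To conclude, cut $I$ into intervals of length $\rho$, bound $g$ on each of them by its minimum and maximum, apply \eqref{eq.bracket}, and let $\rho\to0$.
\end{proof}

\subsection{The variance}

Suppose that $I$ is cut into intervals $J$ of length $r$. Given $h_r$, the variables $N_J(\lambda)$ for two distinct nonadjacent intervals are independent. Therefore
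\begin{equation}\label{eq.var}
\E\operatorname{Var}\Bigl(\sum_JN_J(\lambda)\Bigm|h_r\Bigr)\le3\sum_J\E N_J(\lambda)^2.
\end{equation}
Lemma~\ref{lem.fine} also gives
\begin{equation}\label{eq.condmean}
\E[N_I(\lambda)\mid h_r]\le C_r\lambda^s\max_{[0,1]}e^{sg_r},
\end{equation}
and the maximum is square integrable.

\begin{lemma}\label{lem.second}
For all $I$ and $\lambda$, $\E N_I(\lambda)^2\le C|I|^{3/2}\lambda^{2s}$.
\end{lemma}

\begin{proof}
Let $F(\lambda)\coloneqq\E N(\lambda)^2$, so that $F(\lambda)\le\lambda$ by \eqref{eq.apriori}. Take $r=1/100$. By \eqref{eq.scaling}, \eqref{eq.bracket}, \eqref{eq.var} and \eqref{eq.condmean},
\[
F(\lambda)\le C\lambda^{2s}+\frac6r\E F(\lambda Y_r)
\]
for $\lambda\ge1$. This also holds for $\lambda\le1$, because then $\lambda\le\lambda^{2s}$. By \eqref{eq.zeta}, we have $(6/r)\E Y_r^{2s}\le6\sqrt r<1$ and $(6/r)\E Y_r=6r<1$. Iterating $n$ times bounds $F(\lambda)$ by a convergent geometric series times $\lambda^{2s}$, plus a remainder of at most $(6r)^n\lambda$. Thus $F(\lambda)\le C\lambda^{2s}$, and \eqref{eq.scaling} gives the claim for general $I$.
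\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.weyl}]
Take $r$ with $|I|/r$ an integer. By Lemma~\ref{lem.fine}, \eqref{eq.condmean} and dominated convergence, $\lambda^{-s}\E[N_I(\lambda)\mid h_r]\to cM_r(I)$ in $L^2$. By \eqref{eq.bracket}, \eqref{eq.var} and Lemma~\ref{lem.second},
\[
\limsup_{\lambda\to\infty}\E\bigl(\lambda^{-s}N_I(\lambda)-cM_r(I)\bigr)^2\le C\sqrt r.
\]
Since $M_r(I)\to M(I)$ in $L^2$, letting $r\to0$ completes the proof.
\end{proof}

From now on, we work in the energy window $\win\coloneqq[e^{-L}\Lambda,e^L\Lambda]$, with $L$ fixed and $\Lambda\to\infty$. By monotonicity, Theorem~\ref{thm.weyl} gives
\begin{equation}\label{eq.uniform}
\sup_{\lambda\in\win}|N_I(\lambda)-cM(I)\lambda^s|=\oP(\Lambda^s).
\end{equation}

\section{Spectral averaging and close pairs of eigenvalues}\label{sec.pairs}

In this section, we average over the variable $\xi$ from Lemma~\ref{lem.bump}. This first bounds the expected number of eigenvalues in a small set, and then the number of close pairs. For $X\subset(0,\infty)$ we write $|X|_*\coloneqq\int_X\mathrm{d}\lambda/\lambda$.

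\subsection{Averaging over a bump}

\begin{lemma}\label{lem.average}
Let $\varphi$, $\xi$ and $\G$ be as in Lemma~\ref{lem.bump}. Let $I\subseteq[0,1]$ be an interval and let $J\coloneqq I\cap[p-\eta,q+\eta]$. Consider the string on $I$ with a Dirichlet condition on the right and a $\G$-measurable condition $f\cos\theta_0=f'\sin\theta_0$ on the left. Let $(\tilde\lambda_k,\tilde f_k)$ be its normalized eigenpairs. For every $\G$-measurable random Borel set $X\subseteq(0,E]$,
\[
\E\Bigl[\sum_k\one_X(\tilde\lambda_k)\int_I\varphi\tilde f_k^2\dd\mu\Bigm|\G\Bigr]
\le C\,|X|_*\,\E\bigl[N_J(e^2E)+2\bigm|\G\bigr],
\]
where $C$ depends only on $\E\xi^2$.
\end{lemma}

\begin{proof}
Condition on $\G$ and set $\mu_t\coloneqq e^{(t-\xi)\varphi}\mu$. This family is $\G$-measurable, and $\mu=\mu_\xi$. The eigenvalues for $\mu_t$ are simple and differentiable in $t$. Their signs do not change, and the positive ones satisfy
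\[
\frac{\mathrm{d}}{\mathrm{d}t}\log\tilde\lambda_k(t)=-\int_I\varphi\tilde f_k^2\dd\mu_t\eqqcolon-w_k(t).
\]
Let $\tilde N_t$ be the counting function for $\mu_t$. A change of variables gives, for $j\in\Z$,
\[
\int_j^{j+1}\sum_k\one_X(\tilde\lambda_k(t))w_k(t)\dd t
=\int_X\bigl(\tilde N_{j+1}(\lambda)-\tilde N_j(\lambda)\bigr)\frac{\mathrm{d}\lambda}{\lambda}
\le|X|_*\bigl(N_J(E;\mu_{j+1})+2\bigr).
\]
For the inequality, impose Dirichlet conditions at both ends of $J$, and note that $\mu_t$ does not depend on $t$ outside $J$.

Let $\varrho$ be the density of $\xi$. To $[j,j+1]$ assign the adjacent unit interval closer to $0$, or the interval itself if $j\in\{-1,0\}$. For $t$ in the assigned interval, we have $\max_{[j,j+1]}\varrho\le C\varrho(t)$ and $\mu_{j+1}\le e^2\mu_t$. Each interval is assigned at most twice. Multiplying the last display by $\max_{[j,j+1]}\varrho$ and summing over $j$ proves the lemma.
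\end{proof}

\subsection{Restarting the Pr\"ufer phase}

Fix $R>0$, set $\eps\coloneqq R\Lambda^{-s}$, and define
\[
n_I(u)\coloneqq\#\bigl\{k:|\log(\lambda_k(I)/\Lambda)-u|\le\eps\bigr\}.
\]

\begin{proposition}\label{prop.pairs}
There are events $\Omega_\Lambda$ with $\Prob(\Omega_\Lambda)\to1$ such that for all $I$, $L$ and $R$,
\[
\limsup_{\Lambda\to\infty}\E\Bigl[\one_{\Omega_\Lambda}\int_{-L}^L(n_I(u)-1)_+\dd u\Bigr]\le C_LR^2|I|^{3/2},
\]
where $C_L$ depends only on $L$ and $\gamma$.
\end{proposition}

\begin{proof}
Put $\rho\coloneqq\Lambda^{-3}$ and $K\coloneqq\lceil\log^2\Lambda\rceil$. Let $\Omega_\Lambda$ be the event that $\mu([0,1])\le\Lambda^{1/2}$ and that no subinterval of $[0,1]$ of length $2^{-K}$ has more mass than any subinterval of length $\rho/8$. By \eqref{eq.holder}, $\Prob(\Omega_\Lambda)\to1$. Take $\Lambda$ large and fix $|u|\le L$. Write
\[
I=[a,b],\qquad b'\coloneqq b-\rho,\qquad E\coloneqq\Lambda e^{u-2\eps},\qquad E'\coloneqq\Lambda e^{u+2\eps}.
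\]

We first set up the restart. Let $\theta(x,\lambda)$ be the phase with $\theta(a,\lambda)=0$, and let $\alpha(x)\coloneqq\theta(x,E')-\theta(x,E)$. Since \eqref{eq.prufer} is $\pi$-periodic in $\theta$, once $\alpha$ reaches $\pi$ it stays at least $\pi$. Let $\tau$ be the first point where $\alpha=\pi$. If $\tau\le b'$, then $\alpha(b)\ge\pi$, so
\begin{equation}\label{eq.one}
\tau\le b'\quad\Longrightarrow\quad\text{the string on $I$ has an eigenvalue in } [E,E'].
\end{equation}
For $x\le b'$, let $\tilde n_x$ be the number of eigenvalues in $(E,E')$ of the string on $[x,b]$ with initial phase $\theta(x,E)$ and a Dirichlet condition at $b$. Let $\tau_m$ be the first point of $2^{-m}\Z\cap[a,b']$ where $\alpha\ge\pi$, with $\tau_m=\infty$ if there is none. We claim that on $\Omega_\Lambda$,
\begin{equation}\label{eq.restart}
(n_I(u)-1)_+\le\liminf_{m\to\infty}\one_{\tau_m\le b'}\,\tilde n_{\tau_m}.
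\end{equation}

Suppose that $n\coloneqq n_I(u)\ge2$. The difference of the Dirichlet Green kernels of $[a,b]$ and $[a,b']$ is positive semi-definite, and it is at most $\rho$ on the diagonal. Hence
\[
0\le\lambda_k([a,b])^{-1}-\lambda_k([a,b'])^{-1}\le\rho\,\mu(I)\le\Lambda^{-5/2}.
\]
The string on $[a,b']$ therefore has at least $n$ eigenvalues in $(E,E')$. It follows that $\alpha(b')>\pi$, so $\tau<b'$ and $\tau_m\to\tau$.

Now restart both phases at $\tau_m$ from the value $\theta(\tau_m,E)$. At energy $E$, the restarted phase ends at $\theta(b,E)$. Because $\alpha(\tau_m)\to\pi$, its final value at energy $E'$ converges to $\theta(b,E')-\pi$. The open interval between these two values contains at least $n-1$ multiples of $\pi$. This proves \eqref{eq.restart}.

Next, we show that solutions cannot concentrate at the restart point. On $\Omega_\Lambda$, for $x\le b'$ and any solution $f$ with energy in $(E,E')$,
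\begin{equation}\label{eq.spread}
\int_x^bf^2\dd\mu\le10\int_{x+2^{-K}}^bf^2\dd\mu.
\end{equation}
Indeed, let $S\coloneqq\max_{[x,x+\rho]}|f|$. On $[x,x+\rho]$, the function $f$ differs from its tangent at $x$ by at most $E'\rho\,\mu(I)S\le S/100$. An affine function keeps half of its maximal modulus on the first or the last quarter of an interval. Thus $|f|\ge S/3$ on some interval $J\subseteq[x+\rho/8,x+\rho]$ of length $\rho/8$. Then
\[
\int_x^{x+2^{-K}}f^2\dd\mu\le S^2\mu(J)\le9\int_Jf^2\dd\mu,
\]
which gives \eqref{eq.spread}.

It remains to average over the noise to the right of the restart point. Fix a deterministic $x\le b'$. For $1\le i\le K$, let $\varphi_i$ be the bump for $[x+2^{-i},x+2^{1-i}]$ with margin $2^{-i-1}$. These bumps have the following properties:
\begin{itemize}
\item their Gaussian variables all have variance $(\gamma\log2)^2/3$;
\item their sum is at least $1$ on $[x+2^{-K},b]$;
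\item their supports split into three families of disjoint intervals;
\item their rectangles lie in $\{v>x\}$.
\end{itemize}
The phase $\theta(x,E)$ and the event $\{\tau_m=x\}$ depend only on the noise in $\{v\le x\}$. They are therefore measurable for the $\sigma$-algebra $\G$ of each bump. By \eqref{eq.spread}, on $\Omega_\Lambda$ the count $\tilde n_x$ is at most $10\sum_i\sum_k\one_{(E,E')}(\tilde\lambda_k)\int\varphi_i\tilde f_k^2\dd\mu$. Applying Lemma~\ref{lem.average} to each bump and then \eqref{eq.bracket}, we obtain
\[
\E\bigl[\one_{\Omega_\Lambda}\one_{\tau_m=x}\,\tilde n_x\bigr]\le C\eps\,\E\bigl[\one_{\tau_m=x}(N^*+K)\bigr],
\qquad\text{where } N^*\coloneqq N_I(e^{L+3}\Lambda).
\]
Summing over the grid points $x$ and using \eqref{eq.restart} and Fatou's lemma,
\[
\E\bigl[\one_{\Omega_\Lambda}(n_I(u)-1)_+\bigr]\le C\eps\,\E\bigl[\one_{\tau\le b'}(N^*+K)\bigr].
\]
By \eqref{eq.one}, the set of $u\in[-L,L]$ for which $\tau\le b'$ has measure at most $4\eps N^*$. The expectation in the proposition is thus at most $C\eps^2\E[N^*(N^*+K)]$. Since $K=o(\Lambda^s)$, Lemma~\ref{lem.second} completes the proof.
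\end{proof}

\begin{corollary}\label{cor.gaps}
The number of $k$ with $\lambda_k\in\win$ and $\log(\lambda_{k+1}/\lambda_k)\le\Lambda^{-1/2}$ is $\oP(\Lambda^s)$.
\end{corollary}

\begin{proof}
The quantity $(n_{[0,1]}(u)-1)_+$ counts the consecutive pairs of eigenvalues within the interval that defines $n_{[0,1]}(u)$. Since $s<1/2$, for large $\Lambda$ each pair in the statement is counted for a set of $u\in[-L-1,L+1]$ of measure at least $\eps$. On $\Omega_\Lambda$, the expected number of such pairs is therefore at most $(C_{L+1}R+o(1))\Lambda^s$, and $R>0$ is arbitrary.
\end{proof}

\section{Localization of the eigenfunctions}\label{sec.loc}

We now turn the Weyl law into growth estimates for solutions, and we show that these estimates hold at most eigenvalues. We then compare the spectrum with the spectra of subintervals.

\subsection{Growth of solutions}

\begin{lemma}\label{lem.growth}
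Let $y$ be the solution in \eqref{eq.product}, and let $\delta>0$. With probability tending to $1$,
\begin{equation}\label{eq.upper}
\log|y(x,\lambda)|\le\kappa cM[0,x]\lambda^s+\delta\Lambda^s
\qquad\text{for all } x\in[0,1] \text{ and } \lambda\in\win.
\end{equation}
For each fixed $x\in(0,1]$, the exceptional set
\[
X_{[0,x]}\coloneqq\bigl\{\lambda\in\win:\log|y(x,\lambda)|<\kappa cM[0,x]\lambda^s-\delta\Lambda^s\bigr\}
\]
satisfies $|X_{[0,x]}|_*\to0$ in probability. The same statements hold for the solution started at $1$, with exceptional sets $X_{[x,1]}$.
\end{lemma}

\begin{proof}
Define
\[
\Delta_x\coloneqq\int_0^\infty\bigl|\Lambda^{-s}N_{[0,x]}(\Lambda t)-cM[0,x]t^s\bigr|\frac{\mathrm{d}t}{t(1+t)}.
\]
By Theorem~\ref{thm.weyl}, Lemma~\ref{lem.mean} and dominated convergence, $\E\Delta_x\to0$ for each $x$. Both terms in the integrand are monotone in $x$, and $M$ has no atoms. Hence $\sup_x\Delta_x\to0$ in probability.

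Set $p_x(z)\coloneqq\Lambda^{-s}\log|y(x,\Lambda z)/x|$. For $z\notin[0,\infty)$, integration by parts in \eqref{eq.product} gives
\[
p_x(z)=\operatorname{Re}\int_0^\infty\frac{-z\,\Lambda^{-s}N_{[0,x]}(\Lambda t)}{t(t-z)}\dd t.
\]
It follows that, in probability, uniformly in $x$ and locally uniformly in such $z$,
\[
p_x(z)\longrightarrow\frac{\pi cM[0,x]}{\sin(\pi s)}\operatorname{Re}(-z)^s.
\]
This limit extends continuously to $z=t>0$, where it equals $\kappa cM[0,x]t^s$. Since the zeros are real, $p_x(t)\le p_x(t+i\eta)$. Taking $\eta>0$ small proves \eqref{eq.upper}.

With $t_k\coloneqq\lambda_k([0,x])/\Lambda$ and $\eta\le1$, we also have
\begin{align*}
\int_{e^{-L}}^{e^L}\bigl(p_x(t+i\eta)-p_x(t)\bigr)\dd t
&=\frac{1}{2\Lambda^s}\sum_k\int_{e^{-L}}^{e^L}\log\Bigl(1+\frac{\eta^2}{(t-t_k)^2}\Bigr)\dd t\\
&\le\frac{C_L\eta}{\Lambda^s}\sum_k\frac1{1+t_k}\le C_L\eta\,(\Mt+\Delta_x).
\end{align*}
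Letting $\Lambda\to\infty$ and then $\eta\to0$ shows that $p_x(t)\to\kappa cM[0,x]t^s$ in $L^1([e^{-L},e^L])$, in probability. This gives the claim about $X_{[0,x]}$. The argument from the right endpoint is identical.
\end{proof}

\subsection{The profile of a typical eigenfunction}

\begin{proposition}\label{prop.loc}
Let $\eps>0$. All but $\oP(\Lambda^s)$ of the indices $k$ with $\lambda_k\in\win$ satisfy
\[
\log|f_k(x)|\le-\kappa c\lambda_k^sM[x,x_k]+\eps\Lambda^s
\qquad\text{and}\qquad
\log\max_J|f_k|\ge-\kappa c\lambda_k^s\min_{z\in J}M[z,x_k]-\eps\Lambda^s
\]
for every $x\in[0,1]$ and every closed interval $J\subseteq[0,1]$ of length at least $\eps$.
\end{proposition}

\begin{proof}
Fix an integer $m\ge20/\eps$ and a number $\delta>0$. Put $a_i\coloneqq i/m$, and call the intervals $[a_{j-1},a_j]$, $1\le j\le m$, cells. Let $\varphi_j$ be the bump for the $j$th cell with margin $1/m$, and define
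\[
X^j\coloneqq\bigcup_{1\le i\le j-2}X_{[0,a_i]}\ \cup\bigcup_{j+1\le i\le m-1}X_{[a_i,1]}.
\]
This set depends only on the restrictions of $\mu$ and $M$ to intervals where $\varphi_j=0$. It is therefore measurable for the $\sigma$-algebra $\G$ of that bump. By Lemmas~\ref{lem.average}, \ref{lem.second} and \ref{lem.growth}, and the Cauchy--Schwarz inequality,
\[
\E\sum_k\one_{X^j}(\lambda_k)\int\varphi_jf_k^2\dd\mu\le C\,\E\bigl[|X^j|_*\bigl(N(e^{L+2}\Lambda)+2\bigr)\bigr]=o(\Lambda^s).
\]
Every measure $f_k^2\mu$ gives mass at least $1/m$ to some cell. Thus, for all but $\oP(\Lambda^s)$ indices $k$ with $\lambda_k\in\win$, there is a $j$ such that
\[
\int_{a_{j-1}}^{a_j}f_k^2\dd\mu\ge\frac1m\qquad\text{and}\qquad\lambda_k\notin X^j.
\]

Fix such $k$ and $j$. Assume that \eqref{eq.upper} and its mirror image hold, and that $\Lambda$ is large enough for polynomial factors to be absorbed in $e^{\delta\Lambda^s}$. We have $f_k=f_k'(0)\,y(\cdot,\lambda_k)$. If $j\ge3$, we compare $f_k(x)$ with $f_k(a_{j-2})$, whose modulus is at most $\sqrt{\lambda_k}$. This gives
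\begin{equation}\label{eq.decay}
\log|f_k(x)|\le-\kappa c\lambda_k^sM[x,a_{j-2}]+3\delta\Lambda^s
\qquad\text{for } x\le a_{j-2}.
\end{equation}
On the other hand, $1/m\le\mu([0,1])\max_{[0,a_j]}f_k^2$. Together with \eqref{eq.upper}, this bounds $|f_k'(0)|$ from below. Since $\lambda_k\notin X_{[0,a_i]}$, we obtain
\begin{equation}\label{eq.lower}
\log|f_k(a_i)|\ge-\kappa c\lambda_k^sM[a_i,a_j]-3\delta\Lambda^s
\qquad\text{for } 1\le i\le j-2.
\end{equation}
The mirror estimates hold to the right of $a_{j+1}$. Between $a_{j-2}$ and $a_{j+1}$ we use $|f_k|\le\sqrt{\lambda_k}$.

We now choose the parameters. First take $m$ so large that, with probability as close to $1$ as we wish, every cell has $M$-mass at most $\eps/(20\kappa ce^{sL})$. Then take $\delta<\eps/6$ so small that, again with probability close to $1$, every cell has $M$-mass at least $4\delta e^{sL}/(\kappa c)$. On these events, \eqref{eq.decay} and its mirror give $|f_k|\le e^{-\delta\Lambda^s}$ outside $[a_{j-3},a_{j+2}]$. The median $x_k$ therefore lies in this interval, and the upper bound in the proposition follows.

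For the lower bound, let $z$ be the point of $J$ closest to $x_k$. Starting from $z$, the interval $J$ extends for at least ten cells in a direction leading away from $x_k$. Take a grid point of $J$ in that direction, between six and seven cells from $z$. Either \eqref{eq.lower} or its mirror applies at this point, and the $M$-mass in it exceeds $M[z,x_k]$ by at most the mass of ten cells. This proves the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.loc}]
Take $\Lambda=n^{1/s}$ and fix $\eta\in(0,1)$. By \eqref{eq.uniform}, if $L$ is large, then with probability close to $1$ all $\lambda_k$ with $\eta n\le k\le n$ lie in $\win$. Moreover, $c\Mt\lambda_k^s=k+\oP(n)$ uniformly over the eigenvalues in $\win$. Applying Proposition~\ref{prop.loc} with $\eps\eta/2$ in place of $\eps$ shows that all but $\oP(n)$ of these indices are $\eps$-localized. Finally, let $\eta\to0$.
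\end{proof}

\subsection{Decoupling the string}

\begin{proposition}\label{prop.match}
Let $I\subseteq[0,1]$ be an interval. After discarding $\oP(\Lambda^s)$ elements from each of the sets
\[
\{\lambda_k\in\win:x_k\in I\}\qquad\text{and}\qquad\{\lambda_k(I):k\ge1\}\cap\win,
\]
there is a bijection between them that changes $\log\lambda$ by at most $\Lambda^{-1}$.
\end{proposition}

\begin{proof}
Fix $\eta>0$, and first consider indices whose center lies in $I$ at distance at least $\eta$ from $[0,1]\setminus I$. Since $M$ has full support, Proposition~\ref{prop.loc} shows that all but $\oP(\Lambda^s)$ of them satisfy $|f_k|\le\Lambda^{-2}$ outside the interior of $I$.

Let $G_I$ be the Dirichlet Green operator of $I$, which is self-adjoint on $L^2(I,\mu)$. The function $f_k-\lambda_kG_If_k$ is affine on $I$ and agrees with $f_k$ at the endpoints. Its norm is thus at most $\Lambda^{-2}\mu([0,1])^{1/2}$, while $f_k|_I$ has norm at least $1/2$ for large $\Lambda$. Hence the string on $I$ has an eigenvalue within $\Lambda^{-1}$ of $\lambda_k$ on the logarithmic scale. After discarding the close pairs of Corollary~\ref{cor.gaps}, this assignment is injective.

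Put $A\coloneqq c(e^{sL}-e^{-sL})$. For a closed interval $J$, apply the injection to arbitrarily small neighborhoods of $J$. Using \eqref{eq.uniform} and the absence of atoms of $M$, we get
\begin{equation}\label{eq.centers}
\#\{\lambda_k\in\win:x_k\in J\}\le AM(J)\Lambda^s+\oP(\Lambda^s).
\end{equation}
The same bound holds for the closures of the components of $[0,1]\setminus J$, and the total number of eigenvalues in $\win$ is $A\Mt\Lambda^s+\oP(\Lambda^s)$. So \eqref{eq.centers} is in fact an equality.

Both sets in the statement therefore have $AM(I)\Lambda^s+\oP(\Lambda^s)$ elements. By \eqref{eq.centers}, the centers within $\eta$ of $\partial I$ account for a fraction of $\Lambda^s$ that vanishes as $\eta\to0$. By \eqref{eq.uniform}, only $\oP(\Lambda^s)$ of the assigned eigenvalues fall outside $\win$. The injection thus misses only $\oP(\Lambda^s)$ elements on each side.
\end{proof}

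\section{Poisson convergence}\label{sec.poisson}

We first prove the convergence on the logarithmic energy scale, where multiplying the mass by a constant acts as a translation. Unfolding then gives the results of the introduction.

\subsection{Superposition of short strings}

For $u\in\R$, set
\[
t_u(\lambda)\coloneqq\Lambda^s\bigl(\log(\lambda/\Lambda)-u\bigr)
\qquad\text{and}\qquad
\Xi_u\coloneqq\sum_k\delta_{(t_u(\lambda_k),\,x_k)}.
\]

\begin{proposition}\label{prop.laplace}
For every compact interval $A\subset\R$ and every continuous, compactly supported $F\ge0$ on $\R\times[0,1]$,
\[
\int_Ae^{-\Xi_u(F)}\dd u\longrightarrow\int_A\exp\Bigl(-cse^{su}\iint(1-e^{-F})\dd t\dd M\Bigr)\dd u
\]
in probability as $\Lambda\to\infty$.
\end{proposition}

\begin{proof}
Let $F$ be supported in $[-R,R]\times[0,1]$, let $A'$ be the $1$-neighborhood of $A$, and choose $L$ with $A'\subset(-L,L)$. Constants $C$ in this proof may depend on $F$ and $A$. For an integer $m$ and $0<\eta<1/(2m)$, set
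\[
I_j\coloneqq\Bigl[\frac{j-1}m+\eta,\frac jm\Bigr],\qquad F_j\coloneqq F(\cdot,j/m),\qquad \beta_j\coloneqq\int(1-e^{-F_j})\dd t
\]
for $1\le j\le m$. Define
\[
\psi_j(u)\coloneqq\exp\Bigl(-\sum_kF_j\bigl(t_u(\lambda_k(I_j))\bigr)\Bigr),
\]
\[
P\coloneqq\int_A\prod_j\psi_j(u)\dd u,
\qquad
Q\coloneqq\int_A\exp\Bigl(-cse^{su}\sum_j\beta_jM(I_j)\Bigr)\dd u.
\]

We start by reducing the problem to a comparison of $P$ and $Q$. Each eigenvalue contributes at most $C\Lambda^{-s}$ to $\int_A\Xi_u(F)\dd u$. The bijection of Proposition~\ref{prop.match} moves $t_u$ by at most $\Lambda^{s-1}$. Let $\omega_F$ be a modulus of continuity of $F$. By that proposition and \eqref{eq.centers}, the two sides in the statement differ from $P$ and $Q$, respectively, by at most
\[
C\omega_F(2/m)\Mt+CM\Bigl([0,1]\setminus\bigcup_jI_j\Bigr)+\oP(1).
\]
This is small in probability if $m$ is large and $\eta=m^{-2}$. It suffices to show that $P-Q$ is small in probability when first $\Lambda\to\infty$ and then $m\to\infty$.

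To this end, we shift the $m$ spectra independently. The bumps for the intervals $I_j$ with margin $\eta$ have disjoint rectangles, and each of them vanishes on the other intervals. By Lemma~\ref{lem.bump},
\[
\mu|_{I_j}=e^{\xi_j}\mu'|_{I_j}\qquad\text{and}\qquad M(I_j)=e^{s\xi_j}M'(I_j),
\]
where the $\xi_j$ are independent Gaussians, independent of $(\mu',M')$. Let $\sigma_1,\dots,\sigma_m$ be independent and uniform on $[0,\vartheta]$, with $\vartheta\le1$, and independent of $W$. Replacing $\xi_j$ by $\xi_j+\sigma_j$ turns $(P,Q)$ into a pair $(P^\sigma,Q^\sigma)$ with
\[
P^\sigma=\int_A\prod_j\psi_j(u+\sigma_j)\dd u
\qquad\text{and}\qquad
|Q^\sigma-Q|\le C\vartheta.
\]
For fixed $m$, the total variation distance between the laws of $(\xi_j)$ and $(\xi_j+\sigma_j)$ tends to $0$ with $\vartheta$, and it does not depend on $\Lambda$. It is therefore enough to estimate $P^\sigma-Q$, with bounds that are uniform in $\vartheta$.

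We first compute the mean over $\sigma$. Put
\[
q_j\coloneqq1-\psi_j
\qquad\text{and}\qquad
\ell_j(u)\coloneqq\sum_k\Bigl(1-e^{-F_j(t_u(\lambda_k(I_j)))}\Bigr).
\]
Each term of $\ell_j$ is at most $q_j\le1$, and $q_j\le\ell_j$. Hence $0\le\ell_j-q_j\le(n_{I_j}-1)_+$. Let a bar denote the average over $[u,u+\vartheta]$. By \eqref{eq.uniform}, uniformly in $u\in A$ and in probability,
\[
\bar\ell_j(u)\longrightarrow p_j(u)\coloneqq c\beta_jM(I_j)e^{su}\,\frac{e^{s\vartheta}-1}{\vartheta}.
\]
Now $\E_\sigma P^\sigma=\int_A\prod_j(1-\bar q_j)\dd u$, and $|1-\bar q_j-e^{-p_j}|\le|\bar q_j-p_j|+p_j^2$. Comparing the products factor by factor gives
\begin{equation}\label{eq.meansigma}
|\E_\sigma P^\sigma-Q|\le\sum_j\int_{A'}(n_{I_j}(u)-1)_+\dd u+C\sum_jM(I_j)^2+C\vartheta+\oP(1).
\end{equation}

For the variance, note that
\[
\E_\sigma\bigl[\psi_j(u+\sigma_j)\psi_j(u'+\sigma_j)\bigr]-\bar\psi_j(u)\bar\psi_j(u')
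=\E_\sigma\bigl[q_j(u+\sigma_j)q_j(u'+\sigma_j)\bigr]-\bar q_j(u)\bar q_j(u').
\]
We again compare products whose factors lie in $[0,1]$, and we integrate over $u,u'\in A$. Using $q_j\le\ell_j$ and \eqref{eq.uniform}, we find
\begin{equation}\label{eq.varsigma}
\operatorname{Var}_\sigma P^\sigma\le2\sum_j\Bigl(\int_{A'}q_j\dd u\Bigr)^2\le C\sum_jM(I_j)^2+\oP(1).
\end{equation}

By Proposition~\ref{prop.pairs} and \eqref{eq.M2}, the sums over $j$ on the right of \eqref{eq.meansigma} and \eqref{eq.varsigma} have expectation on $\Omega_\Lambda$ at most $Cm^{-1/2}+o(1)$. We conclude by Markov's and Chebyshev's inequalities, letting $\Lambda\to\infty$, then $\vartheta\to0$, and then $m\to\infty$.
\end{proof}

\subsection{Unfolding}

\begin{proof}[Proof of Theorem~\ref{thm.poisson}]
Take $\Lambda=T^{1/s}$. Any diverging sequence of $T$'s has a subsequence along which Proposition~\ref{prop.laplace} holds almost surely, for all rational intervals $A$ and for a countable convergence-determining family of functions $F$. Fix a realization with this property. If $u$ is sampled from any probability density on $\R$, then $(u,\Xi_u)$ converges in law to $(u,\Xi)$, where $\Xi$ given $u$ is Poisson with intensity $cse^{su}\,\mathrm{d}t\otimes M$.

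Define $u$ by $U=c\Mt e^{su}$. Then
\[
e_k-TU=U\Lambda^s\bigl(e^{st_u(\lambda_k)/\Lambda^s}-1\bigr),
\]
and the increasing map from $t_u(\lambda_k)$ to $e_k-TU$ converges locally uniformly to $t\mapsto sUt$. The image of $\Xi$ under this dilation is Poisson with intensity $\mathrm{d}t\otimes M/\Mt$, whatever the value of $u$. Thus every sequence has a subsequence along which the conditional laws converge almost surely. This is the claimed convergence in probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.spacing}]
The set of $z\in[e_1,e_{n+1}]$ for which $(z,z+t)$ contains no unfolded eigenvalue has measure $\sum_{k\le n}(e_{k+1}-e_k-t)_+$. Since $e_{n+1}/n\to1$ in probability, Theorem~\ref{thm.poisson} with $T=n$ gives
\[
\frac1n\sum_{k\le n}(e_{k+1}-e_k-t)_+\longrightarrow e^{-t}
\]
in probability for each $t>0$. The left side is convex in $t$ and the limit is differentiable. The right derivatives therefore converge in probability as well, which is the claim.
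\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.fixed}]
By the last part of Lemma~\ref{lem.bump}, we can write $\mu=e^\xi\mu'$ and $M=e^{s\xi}M'$, with $\xi$ a Gaussian independent of $(\mu',M')$. The quantities $e_k$, $x_k$ and $M/\Mt$ do not depend on $\xi$. The process in the corollary is $\sum_k\delta_{(e_k-\lambda^sV,\,x_k)}$, where $V\coloneqq c\Mt$ has a density conditionally on $(\mu',M')$.

Theorem~\ref{thm.poisson} with $T=b\lambda^s$ gives the convergence of the conditional Laplace functionals when $V$ is replaced by a uniform variable on $[0,b]$. Along a subsequence, this holds almost surely for all rational $b$. It extends by linearity to step densities, and by approximation in $L^1$ to all densities. We apply it to the conditional density of $V$ and take expectations.
\end{proof}

\end{document}
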